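# Modified scattering for the Maxwell–Dirac system down to the solitary-wave threshold, with large Maxwell field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and modified scattering for the massive Maxwell–Dirac system on $\mathbb R^{1+3}$ when $\langle x\rangle^\sigma\psi_0$ is small in $H^{1+\sigma}$, for any $\sigma>\frac12$. The Maxwell data may be arbitrarily large. The weight exponent is optimal up to the endpoint: for $\sigma<\frac12$ there are arbitrarily small solutions that do not decay.

## 1. Introduction

Let $\beta=\gamma^0$, $\alpha^0=I$ and $\alpha^j=\gamma^0\gamma^j$ be the Dirac matrices. Put $D=-i\nabla$ and
$$H=\alpha^jD_j+\beta,\qquad L=-i\partial_t+H,\qquad \Box=\partial_t^2-\Delta .$$
For a real potential $A$ write $\mathbf A=\alpha^\mu A_\mu$. Indices are lowered with $\operatorname{diag}(-1,1,1,1)$. The Maxwell–Dirac system in Lorenz gauge is
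$$L\psi=\mathbf A\psi,\qquad \Box A_\mu=J_\mu,\qquad J^\mu=J^\mu[\psi]=\psi^\dagger\alpha^\mu\psi,\tag{1.1}$$
with data $(\psi,A,\partial_tA)(0)=(\psi_0,a,\dot a)$. The Lorenz condition propagates if $\dot a_0=\partial_ja_j$ and $\Delta a_0=\partial_j\dot a_j+|\psi_0|^2$. We allow these constraints but do not use them. The system with the opposite sign of $J$ reduces to (1.1) under $(\psi,A)\mapsto(\gamma^2\psi^*,-A)$.

### Known results

Global existence for small, smooth, localized data goes back to Georgiev [G], Flato–Simon–Taflin [FST] and Psarelli [P]. To our knowledge, the weakest decay hypotheses so far are those of Herr, Ifrim and Spitz [HIS]. They prove global existence, pointwise decay and modified scattering when, for some $\nu_0>0$, the quantity
$$\sum_{3j+k\le9}\Big(\||x|^j\nabla^{\le j+k}\psi_0\|_{2}+\||x|^j\nabla^{j+k}(a,\dot a)\|_{\dot H^{1/2}\times\dot H^{-1/2}}\Big)+\|(a,\dot a)\|_{\dot H^{1/2-\nu_0}\times\dot H^{-1/2-\nu_0}}\tag{1.2}$$
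is small.

Cho and Lee [CL1] obtain modified scattering under stronger assumptions. Their recent paper [CL2] relies on [HIS] for existence, and Borges [B] uses the class (1.2) for a Dirac–wave system. Large Maxwell fields were treated for the massive Maxwell–Klein–Gordon system by Fang, Wang and Yang [FWY]. We know of no corresponding theorem for (1.1).

### Results

Fix a smooth radial function $\Phi$ equal to $1/|x|$ for $|x|\ge1$. Let $\dot P_\lambda$, $\lambda\in2^{\mathbb Z}$, be the homogeneous Littlewood–Paley projections. We consider Maxwell data with $a=q\Phi+b$, where $q\in\mathbb R^4$ and $(b,\dot a)=\sum_\lambda\dot P_\lambda(b,\dot a)$. With
$$g_\lambda=\dot P_\lambda(\nabla^2b,\nabla\dot a),\qquad w_\lambda(x)=1+\lambda\langle x\rangle,$$
set
$$\|(a,\dot a)\|_{\mathcal M^\sigma}=|q|+\sup_\lambda\Big\{(\lambda^{\frac12-\sigma}+\lambda)\|w_\lambda^\sigma g_\lambda\|_{1}+\lambda^{\frac12}\|w_\lambda^\sigma g_\lambda\|_{2}\Big\}.$$
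Roughly, $a$ is a Coulomb tail plus a term decaying like $|x|^{-1/2-\sigma}$.

Let $\mathbf v=DH^{-1}$ be the velocity operator. If $\Pi_\pm$ are the positive and negative spectral projections of $H$, then $\chi(\mathbf v)=\sum_\pm\chi(\pm D/\langle D\rangle)\Pi_\pm$. For the time variable we write $\langle t\rangle=1+t$.

**Theorem 1.** For every $\sigma>\frac12$ there is $\delta>0$, and for every $M<\infty$ there is $\epsilon_0(\sigma,M)>0$, such that the following holds whenever
$$\|\langle x\rangle^\sigma\psi_0\|_{H^{1+\sigma}}\le\epsilon\le\epsilon_0,\qquad \|(a,\dot a)\|_{\mathcal M^\sigma}\le M .$$

**(a)** System (1.1) has a global solution with $\psi\in C([0,\infty);H^{3/2})$. It is unique among solutions with $\psi\in C_tH^1$, and it satisfies
$$\|\psi(t)\|_{H^1}\lesssim\epsilon,\qquad \|\langle x\rangle^{\frac12}e^{itH}\psi(t)\|_{H^{3/2}}\lesssim\epsilon\langle t\rangle^\delta,\qquad\|A(t)\|_\infty\lesssim\langle t\rangle^{-1},$$
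$$\|\psi(t)\|_{H^1(B(x,\rho))}\lesssim\epsilon\,(\rho/\langle t\rangle)^{\frac12+\delta}\qquad(x\in\mathbb R^3,\ \rho\ge1).\tag{1.3}$$

**(b)** There is $\psi_\infty\in H^1$ with the following properties. Define a measure on the unit ball by $\int\chi\,d\mathfrak m=\langle\chi(\mathbf v)\psi_\infty,\psi_\infty\rangle$. With $v_0=-1$, put
$$\mathfrak a_\mu(w)=\frac1{4\pi}\int\frac{v_\mu\,d\mathfrak m(v)}{\sqrt{|w-v|^2-|w\times v|^2}},\qquad\Lambda(w)=\mathfrak a_0(w)+w^j\mathfrak a_j(w).$$
Then $\mathfrak a$ is bounded and Hölder continuous, and for $t\ge1$,
$$\|\psi(t)-e^{-itH+i\Lambda(\mathbf v)\log t}\psi_\infty\|_{H^1}\lesssim\epsilon t^{-\delta},\tag{1.4}$$
$$\|tA(t,tw)-\mathfrak a(w)\|_{L^2(|w|<1)}\lesssim t^{-\delta}.\tag{1.5}$$

The implicit constants depend only on $\sigma$ and $M$.

**Theorem 2 (sharpness).** Let $0\le\sigma_0<\frac12<\sigma<1$ and $N\in\mathbb N$. There are Lorenz gauge solutions for which
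$$\|\langle x\rangle^{\sigma_0}\psi_0\|_{H^N}+\|(a,\dot a)\|_{\mathcal M^\sigma}$$
is arbitrarily small, while (1.3) and (1.4) both fail.

Theorem 2 is deduced from the solitary waves of Comech and Stuart [CS]. Compared with [HIS], Theorem 1 makes three improvements:

- The weight on the spinor drops from $\langle x\rangle^3$ to $\langle x\rangle^{1/2+}$.
- Its regularity drops from $H^9$ to $H^{3/2+}$.
- The Maxwell data need not be small.

Our data class contains that of [HIS] (Proposition 7.1). The asymptotics are stated in $L^2$-based norms, since pointwise $t^{-3/2}$ decay fails in our class even for free Dirac waves. The endpoint $\sigma=\frac12$ is left open.

### Method

The main new estimate is a trilinear bound for the retarded interaction (Proposition 3.3). It uses no null structure and no pointwise decay of $\psi$. Its main input is the local decay (1.3), and it closes because the exponent there exceeds $\frac12$. We apply it to a sequence of smooth solutions, commute with one vector field, and interpolate.

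Several ingredients are classical. Estimating retarded integrals by the flux through light cones goes back to Jörgens [J] and Eardley–Moncrief [EM]. Interpolating between a difference bound and a higher-order bound is Tartar's nonlinear interpolation [T]. Combining a slowly growing weighted norm with an asymptotic ODE follows [HN, HIS]. The spinorial boosts are those of [G, HIS], and the Liénard–Wiechert kernel in $\Lambda$ also appears in [CL2].

### Conventions

The hypotheses weaken as $\sigma$ decreases, so we may fix
$$\nu:=\sigma-\tfrac12\le\kappa:=\tfrac1{250},\qquad s_j=\tfrac12+\tfrac{j\nu}4\quad(j=1,2,3),\qquad\delta=10^{-5}\nu .$$
We assume $\epsilon\le1$ and write $\partial=(\partial_t,\nabla)$. The radial function $\varphi\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. The inhomogeneous Littlewood–Paley projections are $P_\lambda$, and a tilde denotes a fattened projection.

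We split $A=W+U$. Here $W$ is the free wave with data $(a,\dot a)$, and $U=\mathcal RJ$, where
$$\mathcal RF(t,x)=\frac1{4\pi}\int_{|y|\le t}F(t-|y|,x+y)\frac{dy}{|y|}.$$

## 2. Linear estimates

For $0\le s\le1$ let $\|f\|_{Z^s}=\|\langle x\rangle^sf\|_{H^{1+s}}$. We use three standard facts:

- $[Z^0,Z^1]_s=Z^s$.
- Smooth Fourier multipliers of order zero are bounded on weighted Sobolev spaces.
- $\|\langle x\rangle^sP_\lambda f\|_2\lesssim\lambda^{-1-s}\|f\|_{Z^s}$.

Since $\alpha^j-\mathbf v^j$ anticommutes with $H$, and $i[H,x_j]=\alpha^j$,
$$e^{itH}\alpha^je^{-itH}=\mathbf v^j+\dot\Xi^j(t),\qquad e^{itH}x_je^{-itH}=x_j+t\mathbf v^j+\Xi^j(t).\tag{2.1}$$
Here $\Xi^j(t)=(2iH)^{-1}(e^{2itH}-1)(\alpha^j-\mathbf v^j)$ is a uniformly bounded Fourier multiplier.

**Lemma 2.1.** Let $u=e^{-itH}f$ with $t\ge0$. Then:

(a) $\|u\|_{H^1(B(x_0,\rho))}\lesssim(\rho/\langle t\rangle)^{s_2}\|f\|_{Z^{s_3}}$ for $\rho\ge1$.

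(b) $\langle t\rangle^{1/2}\|\langle D\rangle^{1/2}u\|_3+\langle t\rangle^{s_2}\|u\|_6\lesssim\|f\|_{Z^{s_3}}$.

(c) $\|xu\|_8\lesssim\|f\|_{Z^1}$.

(d) $\|(e^{i\zeta\cdot x}-e^{it\zeta\cdot\mathbf v})u\|_2\lesssim(|\zeta|^{1/2}+t|\zeta|^2)\|\langle x\rangle^{1/2}f\|_2$ for $\zeta\in\mathbb R^3$.

*Proof.* For dyadic $\lambda,R\ge1$ put $f_{\lambda,R}=1_{R\le\langle x\rangle<2R}P_\lambda f$ and $u_{\lambda,R}=e^{-itH}\tilde P_\lambda f_{\lambda,R}$. Then $u=\sum u_{\lambda,R}$ and
$$\|f_{\lambda,R}\|_2\lesssim\lambda^{-1}(\lambda R)^{-s}\|f\|_{Z^s}.\tag{2.2}$$

(a) The symbols of $e^{-itH}\tilde P_\lambda$ and $\lambda^{-1}\nabla e^{-itH}\tilde P_\lambda$ are finite sums of terms $e^{\pm it\langle\xi\rangle}\chi(\xi/\lambda)$. Here $\chi$ lies in a bounded subset of $C_c^\infty$. After permuting coordinates, we may assume $\langle\xi_3\rangle\sim\lambda$ on the support of each term.

For fixed $\xi_3$, the kernel in $x'=(x_1,x_2)$ is a multiple of
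$$\lambda^2\int_{\mathbb R^2}e^{i\lambda(x'\cdot z\pm t\sqrt{c^2+|z|^2})}\chi(z,\xi_3/\lambda)\,dz,\qquad c=\langle\xi_3\rangle/\lambda\sim1 .$$
The Hessian of $\sqrt{c^2+|z|^2}$ is uniformly nondegenerate on the support, so this kernel is $O(\lambda/t)$. The operator therefore has norm $O(\lambda R\rho/t)$ from $L^2(|x'|\le2R)$ to $L^2(|x'-x_0'|\le\rho)$. Plancherel's theorem in $x_3$ and the trivial $L^2$ bound give
$$\|u_{\lambda,R}\|_{H^1(B(x_0,\rho))}\lesssim\lambda\min(1,\lambda R\rho/\langle t\rangle)\|f_{\lambda,R}\|_2 .$$
Bound the minimum by $(\lambda R\rho/\langle t\rangle)^{s_2}$ and sum using (2.2).

(b) Recall the Klein–Gordon estimate $\|e^{\pm it\langle D\rangle}\tilde P_\lambda\|_{L^1\to L^\infty}\lesssim\lambda^{5/2}t^{-3/2}$. Together with interpolation and the Hölder and Bernstein inequalities, it gives
$$\|u_{\lambda,R}\|_p\lesssim\lambda^\vartheta\min(1,\lambda^{2/3}R/\langle t\rangle)^\vartheta\|f_{\lambda,R}\|_2,\qquad\vartheta=\tfrac32-\tfrac3p.\tag{2.3}$$
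Take $p=3$ and $p=6$, and sum using (2.2).

(c) For $p=8$, (2.2) and (2.3) give
$$\|u\|_8\lesssim\langle t\rangle^{-1}\sum_\lambda\lambda^{\frac98+\frac23-2}\|f\|_{Z^1}\lesssim\langle t\rangle^{-1}\|f\|_{Z^1}.$$
By (2.1), $x_ju=te^{-itH}\mathbf v^jf+e^{-itH}(x_j+\Xi^j)f$. Apply the bound just proved to the first term, and $H^2\subset L^8$ to the second.

(d) We may assume $f=\Pi_\pm f$. Then $e^{i\zeta\cdot x}u=e^{\mp it\langle D-\zeta\rangle}e^{i\zeta\cdot x}f$. Now use $|e^{i\zeta\cdot x}-1|\lesssim|\zeta|^{1/2}|x|^{1/2}$ and $\langle\xi-\zeta\rangle=\langle\xi\rangle-\zeta\cdot\xi/\langle\xi\rangle+O(|\zeta|^2)$. ∎

Put
$$K_j=t\partial_j+x_j\partial_t,\qquad\|B\|_{\mathcal W}=\sup_{t\ge0}\langle t\rangle\|\nabla^{\le1}B(t)\|_\infty,\qquad c_n=(n+1)2^{-\sigma n}.$$

**Lemma 2.2.** There are smooth real free waves $W^n$, $n\ge0$, such that
$$\|W^n\|_{\mathcal W}\lesssim1,\quad\|W-W^n\|_{\mathcal W}\lesssim c_n,\quad\|\nabla W^n\|_{\mathcal W}+\|K_jW^n\|_{\mathcal W}\lesssim2^nc_n,\tag{2.4}$$
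$$\|\dot P_\lambda\partial W^n(t)\|_2+\|\dot P_\lambda\partial W(t)\|_2\lesssim\lambda^{1/2}.\tag{2.5}$$
Moreover,
$$|W(t,x)|\lesssim\langle t\rangle^{-1}(1+(t-|x|)_+)^{-\nu}.\tag{2.6}$$

*Proof.* Let $h$ be the odd extension of $r\Phi(r)$. The wave with data $(q\Phi,0)$ is
$$W_C=q\,\frac{h(r+t)+h(r-t)}{2r}.$$
It is smooth. For $t+r\ge3$ it equals $q(1+h(r-t))/2r$, which vanishes for $r\le t-1$. Since $(t\partial_r+r\partial_t)h(r-t)=(t-r)h'(r-t)$, the functions $W_C$, $\nabla W_C$ and $K_jW_C$ lie in $\mathcal W$, and $W_C$ satisfies (2.6). It satisfies (2.5) because $|\hat\Phi(\xi)|\lesssim|\xi|^{-2}$.

For $l\ge0$ let $g_{\lambda,l}=1_{2^l\le w_\lambda<2^{l+1}}\,g_\lambda$. This vanishes unless $\lambda\le2^{l+1}$. Recover $(b,\dot a)$ from $(\nabla^2b,\nabla\dot a)$ by the operators $\Delta^{-1}\operatorname{tr}$ and $\Delta^{-1}\operatorname{div}$. Inserting fattened projections, we get $W-W_C=\sum_{\lambda,l}W_{\lambda,l}$, with real waves
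$$W_{\lambda,l}=\sum_\pm e^{\pm it|D|}\lambda^{-2}\chi_\pm(D/\lambda)g_{\lambda,l},\qquad\chi_\pm\in C_c^\infty(\mathbb R^3\setminus0).$$
By stationary phase, the kernels of these multipliers are bounded by
$$C\lambda(1+\lambda t)^{-1}(1+\lambda|t-|x||)^{-1}.\tag{2.7}$$
Use Bernstein's inequality when $t\le1\le\lambda$, and (2.7) otherwise. This gives
$$\|W_{\lambda,l}\|_{\mathcal W}\lesssim(1+\lambda)\|g_{\lambda,l}\|_1+1_{\lambda\ge1}\lambda^{1/2}\|g_{\lambda,l}\|_2\lesssim\min(\lambda^\nu,1)2^{-\sigma l}.$$

Applying $\nabla$ costs a factor $\lambda\lesssim2^l$. We have $K_je^{\pm it|D|}=\pm ie^{\pm it|D|}x_j|D|$, and $\lambda|x|\lesssim2^l$ on the support of $g_{\lambda,l}$. Hence applying $K_j$ also costs a factor $O(2^l)$. Thus
$$W^n=W_C+\sum_{l\le n}\sum_\lambda W_{\lambda,l}$$
satisfies (2.4). Bernstein's inequality and $\sum_l\|g_{\lambda,l}\|_1\lesssim1$ give (2.5).

Finally, let $d=t-|x|\ge1$. Since $1+\lambda d\le(1+\lambda|t-|x-y||)\,w_\lambda(y)$, (2.7) yields
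$$|(W-W_C)(t,x)|\lesssim t^{-1}\sum_\lambda\lambda^\nu(1+\lambda d)^{-\sigma}\lesssim t^{-1}d^{-\nu}.\qquad∎$$

## 3. The retarded interaction

**Lemma 3.1 (cone flux).** Let $I$ be a compact interval. Let $V\in C^1(I;C_b^\infty)$ be real, with $\|V\|_{L^\infty}+\|\partial V\|_{L^1(I;L^\infty)}\lesssim1$. For every $(t_0,x_0)\in\mathbb R^{1+3}$ and $t_1\in I$,
$$\Big(\int_{t_0\pm|y|\in I}|u(t_0\pm|y|,x_0+y)|^2dy\Big)^{1/2}\lesssim\|u(t_1)\|_{H^1}+\|(L-\mathbf V)u\|_{L^1(I;H^1)} .$$

*Proof.* By Duhamel's formula, Minkowski's inequality and density, it suffices to treat regular solutions of $(L-\mathbf V)u=0$. With $\mathcal D_\mu=\partial_\mu-iV_\mu$, the equation reads $\mathcal D_0u=-(\alpha^j\mathcal D_j+i\beta)u$. Hence
$$\mathcal D_0^2u-\sum_j\mathcal D_j^2u+u=O(|\partial V||u|).$$
Put $e=\sum_\mu|\mathcal D_\mu u|^2+|u|^2$ and $p_j=2\operatorname{Re}\,(\mathcal D_0u)^\dagger\mathcal D_ju$. Then $e\sim|u|^2+|\nabla u|^2$ and
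$$\partial_te-\operatorname{div}p=O(|\partial V|e).$$
Gronwall's inequality gives $\int e\,dx\lesssim\|u(t_1)\|_{H^1}^2$ on $I$. Now integrate the identity over the part of the solid cone with $t\in I$. The lateral flux density is $e\pm p\cdot y/|y|\ge|u|^2$. All other terms are $O(\|u(t_1)\|_{H^1}^2)$. ∎

Split $\mathcal R=\sum\mathcal R_\rho$ over dyadic $\rho\ge1$. The piece $\mathcal R_1$ integrates over $|y|\le1$, and the others over $\rho/2<|y|\le\rho$. Each $\mathcal R_\rho$ has a positive kernel and commutes with $\nabla$. Its space-time adjoint $\mathcal R_\rho^*$ is the same integral over the forward cone. Set
$$\|u\|_{S(I)}=\|u\|_{L^\infty(I;H^1)}+\|Lu\|_{L^1(I;H^1)}.$$
Then, pointwise,
$$\mathcal R_\rho(1_I|u|^2)+\mathcal R^*_\rho(1_I|u|^2)\lesssim\rho^{-1}\|u\|_{S(I)}^2.\tag{3.1}$$
For $\rho\ge2$ this is Lemma 3.1 with $V=0$. For $\rho=1$ it follows from the trace inequality $\int_{|y|=r}|u(x+y)|^2dS\le r\|\nabla u\|_2^2$.

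Below, a product of spinors means any product of their components or of the complex conjugates of these.

**Lemma 3.2.** Let $B=\mathcal R_\rho(1_{I'}u_2u_3)$ and $\mathcal P=\|u_1\|_{S(I)}\|u_2\|_{S(I')}\|u_3\|_{S(I')}$. Then
$$\|B\,\nabla^{\le1}u_1\|_{L^2(I\times\mathbb R^3)}\lesssim\rho^{-1}|I|^{1/2}\mathcal P,\qquad\|u_1\nabla B\|_{L^2(I\times\mathbb R^3)}\lesssim\rho^{-1}|I'|^{1/2}\mathcal P .$$

*Proof.* Cauchy–Schwarz and (3.1) give $|B|\lesssim\rho^{-1}\|u_2\|_{S(I')}\|u_3\|_{S(I')}$, which proves the first bound.

For the second, by symmetry let the derivative fall on $u_2$. Cauchy–Schwarz and Fubini's theorem give
$$\iint1_I|u_1|^2|\mathcal R_\rho(1_{I'}u_3\nabla u_2)|^2\le\|\mathcal R_\rho(1_{I'}|u_3|^2)\|_\infty\iint1_{I'}|\nabla u_2|^2\,\mathcal R_\rho^*(1_I|u_1|^2).$$
Apply (3.1) twice. ∎

No flux bound is needed for the differentiated factor, so no derivative is lost.

Fix $T_*$, and intersect all time intervals with $[0,T_*]$. Let $I_k=\{2^k\le\langle t\rangle\le2^{k+1}\}$ for $k\ge0$, and define
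$$\|G\|_N=\sup_k2^{(\frac12-\delta)k}\|G\|_{L^2(I_k;H^1)},\qquad\|u\|_X=\sup_t\langle t\rangle^{-\delta}\|u(t)\|_{H^1}+\|Lu\|_N,$$
$$\|\psi\|_Y=\sup_t\|\psi(t)\|_{H^1}+\sup_{t,\,x,\,1\le\rho\le\langle t\rangle}\Big(\frac{\langle t\rangle}\rho\Big)^{s_1}\Big(\|\psi(t)\|_{H^1(B(x,\rho))}+\|L\psi\|_{L^1([t,t+\rho];H^1)}\Big).$$
Directly from the definitions,
$$\|u\|_{S(I_k)}\lesssim2^{\delta k}\|u\|_X,\qquad\|\psi\|_{S(I_k)}\lesssim\|\psi\|_Y,\qquad\|Bu\|_N\lesssim\|B\|_{\mathcal W}\|u\|_X.\tag{3.2}$$

We also need localized bounds. Tile $\mathbb R^3$ by cubes $Q$ of side $\rho\ge1$. Let $\chi_Q$ be smooth cutoffs at scale $\rho$, equal to $1$ within distance $2\rho$ of $Q$ and supported within distance $3\rho$. If $I$ has length at most $2\rho$ and left endpoint $t_1$, with $\rho\le\langle t_1\rangle$, then
$$\sup_Q\|\chi_Q\psi\|_{S(I)}\lesssim\Big(\frac\rho{\langle t_1\rangle}\Big)^{s_1}\|\psi\|_Y,\qquad\sum_Q\|\chi_Qu\|_{S(I)}^2\lesssim\|u\|_{S(I)}^2.\tag{3.3}$$
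Indeed, $L(\chi_Qu)=\chi_QLu-i\alpha^j(\partial_j\chi_Q)u$, and $|I|\,\|\nabla\chi_Q\|_{C^1}\lesssim1$. This gives the first bound. For the second, use in addition the energy inequality
$$\|\chi_Qu\|_{S(I)}\lesssim\|\chi_Qu(t_1)\|_{H^1}+\|L(\chi_Qu)\|_{L^1(I;H^1)},$$
and take the $\ell^2_Q$ norm with Minkowski's inequality.

**Proposition 3.3.** Uniformly in $T_*$,
$$\|\psi\,\mathcal R(\psi'u)\|_N\lesssim\|\psi\|_Y\|\psi'\|_Y\|u\|_X.\tag{3.4}$$
If $U=\mathcal RJ[\psi]$, then
$$\|Uu\|_N\lesssim\Big(\|\psi\|_Y^2+\sup_t\langle t\rangle\|U(t)\|_\infty\Big)\|u\|_X.\tag{3.5}$$

*Proof.* The term $U\nabla^{\le1}u$ in (3.5) is controlled by the supremum, so only $u\nabla U$ remains there. Normalize the $X$ and $Y$ norms to one. Fix $k$ and put $T=2^k$. We must bound the relevant $L^2(I_k\times\mathbb R^3)$ norms by $CT^{\delta-1/2}$. Only $\rho\le2T$ contribute.

*Case $\rho\le T/2$.* Divide $I_k$ into at most $T/\rho$ intervals $I$ of length at most $\rho$. Put $I'=I+[-\rho,0]\subset I_{k-1}\cup I_k$. On $I\times Q$, the contribution of $\mathcal R_\rho$ is unchanged if we multiply all three factors by $\chi_Q$ and restrict the source to $I'$.

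Apply Lemma 3.2 and sum in $\ell^2_Q$. Use the first bound of (3.3) for the two $Y$ factors and the second for $u$. The norm over $I\times\mathbb R^3$ is then at most $C\rho^{-1/2}(\rho/T)^{2s_1}T^\delta$. Square summation over $I$ gives
$$CT^{\delta-1/2}(\rho/T)^{2s_1-1}.$$
This is summable in $\rho$ because $s_1>\frac12$.

*Case $\rho\in\{T,2T\}$.* Split the source time into the intervals $I_j$, $j\le k$, and use Lemma 3.2 with (3.2). For (3.4) we obtain
$$\sum_{j\le k}T^{-1}T^{1/2}2^{\delta j}\lesssim T^{\delta-1/2}.$$
For $u\nabla U$, the second bound of Lemma 3.2 gives $\sum_{j\le k}T^{-1}2^{j/2}T^\delta\lesssim T^{\delta-1/2}$. ∎

## 4. Weighted bounds

We have $Z^\sigma\subset(Z^0,Z^1)_{\sigma,\infty}$, and $C_c^\infty$ is dense in $Z^1$. So there are $\psi_0^n\in C_c^\infty$ with
$$\|\psi_0-\psi_0^n\|_{H^1}+2^{-n}\|\psi_0^n\|_{Z^1}\lesssim\epsilon2^{-\sigma n}.\tag{4.1}$$
Interpolating consecutive differences and summing shows that $\|\psi_0^n\|_{Z^{s_3}}\lesssim\epsilon$.

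Let $(\psi^n,A^n)$ solve (1.1) with $\psi^n(0)=\psi_0^n$ and $A^n=W^n+U^n$, where $U^n=\mathcal RJ[\psi^n]$. By the classical theory of semilinear hyperbolic systems, $\psi^n$ and $U^n$ are smooth and compactly supported in $x$. They continue as long as they remain bounded. Put
$$\mathcal B^n(T_*)=\|\psi^n\|_Y+\sup_{t\le T_*}\big(\langle t\rangle\|U^n(t)\|_\infty+\|\nabla U^n(t)\|_{8/3}\big).$$

**Proposition 4.1.** There is $\eta=\eta(\sigma,M)\in(0,1)$ with the following property. Suppose that for all $m\le n$ the solution $\psi^m$ exists on $[0,T_*]$ and $\mathcal B^m(T_*)\le\eta$. Let $u^m=\psi^m-\psi^{m-1}$, with $\psi^{-1}=0$. Then, for $m\le n$,
$$\sup_{t\le T_*}\langle t\rangle^{-\delta}\|e^{itH}u^m(t)\|_{Z^{s_3}}+\|\langle D\rangle^{1/2}u^m\|_X\lesssim\epsilon2^{s_3m}c_m .\tag{4.2}$$
The right side is summable in $m$.

*Proof.* All norms below are finite, by smoothness and compact support.

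**Step 1: the linear equation.** Suppose $(L-\mathbf W^m)u=G$. Since $\mathbf W^m$ is Hermitian,
$$\tfrac d{dt}\|u\|_2\le\|G\|_2,\qquad\tfrac d{dt}\|\nabla u\|_2\le C\langle t\rangle^{-1}\|u\|_2+\|\nabla G\|_2 .$$
This system is triangular, so the size of $W^m$ affects constants but not exponents. Using $\int_0^t\|G\|_{H^1}\lesssim\langle t\rangle^\delta\|G\|_N$, we obtain
$$\|u\|_X\lesssim\|u(0)\|_{H^1}+\|G\|_N.$$
By (3.5), $\|\mathbf U^mu\|_N\lesssim\eta\|u\|_X$. For small $\eta$ it follows that
$$\|u\|_X\lesssim\|u(0)\|_{H^1}+\|(L-\mathbf A^m)u\|_N.\tag{4.3}$$
In particular, $\|\psi^m\|_X\lesssim\epsilon$.

**Step 2: differences.** For $m\ge1$,
$$(L-\mathbf A^m)u^m=(\mathbf W^m-\mathbf W^{m-1})\psi^{m-1}+(\mathbf U^m-\mathbf U^{m-1})\psi^{m-1}.$$
By (2.4), (3.2) and (3.4), the right side has $N$ norm $O(\epsilon c_m+\eta^2\|u^m\|_X)$. Hence (4.1) and (4.3) give
$$\|u^m\|_X\lesssim\epsilon c_m.\tag{4.4}$$

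**Step 3: one vector field.** We drop the index $m$ from the solution. The argument of Step 2, applied to $(L-\mathbf A)\partial_j\psi=(\partial_j\mathbf A)\psi$, gives $\|\nabla\psi\|_X\lesssim\epsilon2^mc_m$.

The anticommutation relations give $L(K_j-\frac12\alpha^j)=(K_j+\frac12\alpha^j)L$. Thus $u=(K_j-\frac12\alpha^j)\psi$ satisfies
$$(L-\mathbf A)u=(K_j\mathbf A)\psi+(A_j+\alpha^jA_0)\psi,\qquad\|u(0)\|_{H^1}\lesssim\|\psi(0)\|_{Z^1}.$$
The last term of the equation is $O(\epsilon)$ in $N$, by (3.2) and (3.5). Since $K_j$ commutes with $\Box$,
$$K_jU=\mathcal R(K_jJ)+B,\qquad B=\frac{\sin t|D|}{|D|}\big(x_jJ(0)\big).$$
For $t\ge1$ use the classical estimate $\||D|^{-1}\sin(t|D|)h\|_\infty\lesssim t^{-1}\|\nabla h\|_1$. For $t\le1$ use Sobolev embedding. Since $H^{1+s_3}$ is an algebra,
$$\|B\|_{\mathcal W}\lesssim\|\nabla^{\le2}(xJ(0))\|_1+\|xJ(0)\|_{H^{1+s_3}}\lesssim\|\psi(0)\|_{Z^1}\|\psi(0)\|_{Z^{s_3}}\lesssim2^mc_m .$$
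Also, $K_jJ$ is a sum of products $\psi u$ and $\psi\psi$. Hence (2.4), (3.2) and (3.4) give
$$\|(K_j\mathbf A)\psi\|_N\lesssim\epsilon2^mc_m+\eta^2\|u\|_X.$$
By (4.3),
$$\|\nabla\psi\|_X+\|(K_j-\tfrac12\alpha^j)\psi\|_X\lesssim\epsilon2^mc_m.\tag{4.5}$$

**Step 4: from boosts to weights.** Let $f=e^{itH}\psi$. The operator $K_j-\frac12\alpha^j$ preserves free solutions, and $\partial_t\psi=-iH\psi+i\mathbf A\psi$. Therefore
$$(K_j-\tfrac12\alpha^j)\psi=e^{-itH}(-ix_jH-\tfrac12\alpha^j)f+ix_j\mathbf A\psi .$$
By ellipticity of $H$ and (4.5),
$$\|f\|_{Z^1}\lesssim\epsilon2^mc_m\langle t\rangle^\delta+\|x\mathbf A\psi\|_{H^1}.$$
By (2.1) and Lemma 2.1(c),
$$\begin{aligned}\|x\mathbf A\psi\|_{H^1}&\lesssim\langle t\rangle^{-1}\|x\psi\|_{H^1}+\|\nabla U\|_{8/3}\|x\psi\|_8\\&\lesssim\|f\|_{H^1}+\langle t\rangle^{-1}\|xf\|_2^{1/2}\|f\|_{Z^1}^{1/2}+\eta\|f\|_{Z^1}.\end{aligned}$$
The equation $(L-\mathbf A)(x_j\psi)=-i\alpha^j\psi$, conservation of $\|\psi\|_2$, and (2.1) imply $\|xf\|_2\lesssim\langle t\rangle\|\psi(0)\|_{Z^1}$. Young's inequality and absorption now give
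$$\|e^{itH}\psi^m(t)\|_{Z^1}\lesssim\epsilon2^mc_m\langle t\rangle^\delta.\tag{4.6}$$

**Step 5: interpolation.** By the triangle inequality, (4.6) and the gradient bound in (4.5) also hold for $u^m$. Interpolating them with (4.4) proves (4.2). ∎

## 5. Removing the growth

In this section $(\psi,A)$ is a solution on $[0,T_*]$. Its free field is $W$ or one of the $W^n$, and $f=e^{itH}\psi$. We assume
$$\|f(t)\|_{Z^{s_3}}\lesssim\epsilon\langle t\rangle^\delta,\qquad\|\langle D\rangle^{1/2}(\mathbf A\psi)\|_N\lesssim\epsilon,\qquad\|A(t)\|_\infty\lesssim\langle t\rangle^{-1}.\tag{5.1}$$
Under the hypotheses of Proposition 4.1, these bounds hold for $\psi^n$.

Lemma 2.1(b) and the fractional Leibniz rule give
$$\|\psi\|_3\lesssim\epsilon\langle t\rangle^{\delta-\frac12},\qquad\|J\|_{H^{1/2}}\lesssim\|\langle D\rangle^{\frac12}\psi\|_3\|\psi\|_6\lesssim\epsilon^2\langle t\rangle^{2\delta-\frac12-s_2}.$$
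The last bound is integrable in time. Apply the wave energy inequality, with $H^{1/2}\subset L^{8/3}$, $L^{3/2}\subset\dot H^{-1/2}$ and (2.5). We get
$$\|\nabla U(t)\|_{8/3}\lesssim\epsilon^2,\qquad\|\dot P_\lambda\partial A(t)\|_2\lesssim\lambda^{1/2}\langle t\rangle^{2\delta}.\tag{5.2}$$

Let $\theta\in[10^{-3},10^{-1}]$, so that $\delta\le\theta/100$. Define
$$\ell=\langle t\rangle^{\theta-1},\qquad V=\varphi(D/\ell)A,\qquad E=(\mathbf A-\mathbf V)\psi,$$
$$\Theta(t,v)=\int_0^t(V_0+v^jV_j)(\tau,\tau v)\,d\tau,\qquad\tilde f(t)=e^{-i\Theta(t,\mathbf v)}f(t).$$
The phase $\Theta$ is real.

**Lemma 5.1.** We have
$$\|V\|_\infty\lesssim\langle t\rangle^{-1},\quad\|\partial V\|_\infty\lesssim\langle t\rangle^{-\frac32},\quad\|A-V\|_2\lesssim\langle t\rangle^{\frac12-\frac\theta2+2\delta},\tag{5.3}$$
$$\|E\|_{L^2(I_k;H^1)}\lesssim\epsilon2^{-k(\frac12+\frac\theta{25})},\tag{5.4}$$
$$\|\tilde f(t')-\tilde f(t)\|_{H^1}\lesssim\epsilon\langle t\rangle^{-\theta/25}\qquad(t\le t').\tag{5.5}$$

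*Proof.* The bound for $V$ follows from (5.1). Summing (5.2) over dyadic frequencies gives
$$\|\hat V\|_1\lesssim\ell\langle t\rangle^{2\delta},\qquad\|\partial V\|_\infty\lesssim\ell^2\langle t\rangle^{2\delta},\qquad\|A-V\|_2\lesssim\ell^{-1/2}\langle t\rangle^{2\delta}.$$
Here the time derivative of the cutoff costs $\langle t\rangle^{-1}\le\ell$. This proves (5.3).

Next,
$$\|E\|_2\lesssim\|A-V\|_2^{1/3}\|A-V\|_\infty^{2/3}\|\psi\|_3\lesssim\epsilon\langle t\rangle^{-1-\frac\theta6+2\delta}\le\epsilon\langle t\rangle^{-1-\frac\theta7}.$$
By (5.1) and $\ell\le1$, we also have $\|E\|_{L^2(I_k;H^{3/2})}\lesssim\epsilon2^{k(\delta-1/2)}$. Interpolation gives (5.4), since $\frac\theta{21}-\frac{2\delta}3\ge\frac\theta{25}$.

Put $\mathcal V_\mu=V_\mu(t,t\mathbf v)$. Fourier inversion and Lemma 2.1(d) give
$$\|(V_\mu-\mathcal V_\mu)\psi\|_2\lesssim\epsilon\langle t\rangle^{3\delta}\ell(\ell^{1/2}+t\ell^2)\lesssim\epsilon\langle t\rangle^{-5/4}.$$
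Since $\partial_tf=ie^{itH}\mathbf A\psi$, identity (2.1) yields
$$\partial_t\tilde f=ie^{-i\Theta}\,\dot\Xi^j\,\mathcal V_jf+O_{L^2}(\epsilon\langle t\rangle^{-1-\theta/7}).$$
Integrate the first term by parts in time. In operator norm, $\Xi=O(1)$, both $\mathcal V$ and $\partial_t\Theta$ are $O(\langle t\rangle^{-1})$, and $\partial_t\mathcal V=O(\langle t\rangle^{-3/2})$. Charge conservation gives $\|f\|_2+\langle t\rangle\|\partial_tf\|_2\lesssim\epsilon$. Hence
$$\|\tilde f(t')-\tilde f(t)\|_2\lesssim\epsilon\langle t\rangle^{-\theta/7}.$$
On each $I_k$, interpolate this with $\|\tilde f\|_{H^{3/2}}\lesssim\epsilon2^{\delta k}$. Summing over $k$ gives (5.5). ∎

**Proposition 5.2.** Under (5.1),
$$\|\psi\|_Y\lesssim\epsilon,\qquad\langle t\rangle\|U(t)\|_\infty+\|\nabla U(t)\|_{8/3}\lesssim\epsilon^2.$$

*Proof.* The bound for $\nabla U$ is in (5.2). Take $\theta=1/10$, so that $\theta/25=\kappa$. Then (5.5) gives $\|\psi(t)\|_{H^1}\lesssim\epsilon$.

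*The source term.* Let $1\le\rho\le\langle t\rangle$ and $r=\rho/\langle t\rangle$. Since $L\psi=\mathbf V\psi+E$, (5.3) and (5.4) give
$$\|L\psi\|_{L^1([t,t+\rho];H^1)}\lesssim\epsilon r+\epsilon\rho^{1/2}\langle t\rangle^{-\frac12-\kappa}\lesssim\epsilon r^{s_1}.$$

*Concentration in velocity.* For $0<r\le1$ and $w\in\mathbb R^3$, put $\chi(v)=\varphi((v-w)/2r)$ and $t_0=r^{-1/\kappa}$. For $\tau\ge t_0$, Fourier inversion and Lemma 2.1(d) give
$$\|(\chi(x/\tau)-\chi(\mathbf v))\nabla^{\le1}\psi(\tau)\|_2\lesssim\epsilon\tau^\delta\big((r\tau)^{-1/2}+r^{-2}\tau^{-1}\big)\lesssim\epsilon r.\tag{5.6}$$
The phase commutes with $\chi(\mathbf v)$. For $t\ge t_0$, apply (5.5) between $t_0$ and $t$, and then (5.6) and Lemma 2.1(a) at time $t_0$:
$$\|\chi(\mathbf v)\psi(t)\|_{H^1}\lesssim\|\chi(\mathbf v)\psi(t_0)\|_{H^1}+\epsilon r\lesssim\epsilon r^{s_2}t_0^\delta+\epsilon r\lesssim\epsilon r^{s_1}.\tag{5.7}$$
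We used $\delta/\kappa\le s_2-s_1$.

*Concentration in space.* Consider a ball $B(x_0,\rho)$ with $1\le\rho\le\langle t\rangle$, and take $r=\rho/\langle t\rangle$. If $t\le t_0$, Lemma 2.1(a) gives
$$\|\psi(t)\|_{H^1(B(x_0,\rho))}\lesssim\epsilon r^{s_2}t_0^\delta\lesssim\epsilon r^{s_1}.$$
If $t>t_0$, the same bound follows from (5.6) and (5.7) with $w=x_0/t$. Thus $\|\psi\|_Y\lesssim\epsilon$.

*The potential.* We have $|U|\lesssim\mathcal R|\psi|^2$. For $t\le2$, use (3.1). For $t\ge2$, (3.1) and (3.3) give
$$\sum_{\rho\le t/2}\mathcal R_\rho|\psi|^2(t,x)\lesssim\epsilon^2\sum_{\rho\le t/2}\rho^{-1}(\rho/t)^{2s_1}\lesssim\epsilon^2t^{-1}.$$
In the remaining part of $\mathcal R$ we have $|y|\ge t/4$. Apply Lemma 3.1 on $[0,t]$ with the potential $V$, which is admissible by (5.3). By (5.4), this part is at most
$$Ct^{-1}\big(\|\psi(0)\|_{H^1}+\|E\|_{L^1H^1}\big)^2\lesssim\epsilon^2t^{-1}.\qquad∎$$

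## 6. Proof of Theorem 1

### Part (a)

We show by induction on $n$ that $\psi^n$ is global and $\mathcal B^n\le C\epsilon\le\eta/2$, with $C$ independent of $n$.

The function $\mathcal B^n(T_*)$ is continuous, and $\mathcal B^n(0)\lesssim\epsilon$. As long as $\mathcal B^n(T_*)\le\eta$, the induction hypothesis and Propositions 4.1 and 5.2 give $\mathcal B^n(T_*)\le C(\sigma,M)\epsilon$. For small $\epsilon_0$ this closes the continuity argument. By (4.5), $\|\psi^n\|_{H^2}$ stays bounded on bounded intervals, so $\psi^n$ is global.

By (4.2), $e^{itH}\psi^n$ converges in $Z^{s_3}$, locally uniformly in time, and $\langle D\rangle^{1/2}\psi^n$ converges in $X$. Hence $U^n$ converges in $H^{2+s_3}$, locally uniformly in time. Also $W^n\to W$ in $\mathcal W$. The limit solves (1.1) and satisfies (5.1) for every $T_*$. Proposition 5.2 gives the remaining bounds in (a).

For uniqueness we argue as in [HIS, §3]. Let $\psi'\in C_tH^1$ be another solution with the same data. On bounded time intervals,
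$$\|(U-U')(t)\|_3\lesssim\int_0^t\|J-J'\|_{3/2}\lesssim\int_0^t\|\psi-\psi'\|_2,\qquad\tfrac d{dt}\|\psi-\psi'\|_2\lesssim\|U-U'\|_3\|\psi'\|_6 .$$
Gronwall's inequality gives $\psi=\psi'$.

### Part (b)

**The limiting measure.** By (5.5) with $\theta=1/10$, the function $\tilde f$ converges in $H^1$. Its limit defines a measure $\mathfrak m$ on the open unit ball, with
$$\Big|\langle\chi(\mathbf v)f(t),f(t)\rangle-\int\chi\,d\mathfrak m\Big|\lesssim\epsilon^2\langle t\rangle^{-\kappa}\sup|\chi|.\tag{6.1}$$
Let $\gamma(v)=(1-|v|^2)^{-1/2}$, so that $\gamma(\mathbf v)=\langle D\rangle$. Letting $t\to\infty$ in (5.7) and in the $H^1$ bound gives
$$\int_{B(w,r)}\gamma^2\,d\mathfrak m\lesssim\epsilon^2\min(r,1)^{1+\nu/2}.\tag{6.2}$$

Put $d(v,w)=(|w-v|^2-|w\times v|^2)^{1/2}$. For fixed $v$, this is the norm $(|z|^2-|z\times v|^2)^{1/2}$ of $z=w-v$, and it lies between $|z|/\gamma(v)$ and $|z|$. So, with $c=\nu/4$,
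$$|d(v,w)^{-1}-d(v,w')^{-1}|\le|w-w'|^c\,\gamma(v)^2\big(|w-v|^{-1-c}+|w'-v|^{-1-c}\big).$$
By (6.2), the function $\mathfrak a_\mu=\frac1{4\pi}\int v_\mu\,d(v,\cdot)^{-1}\,d\mathfrak m(v)$ is bounded and $c$-Hölder on $\mathbb R^3$, with norm $O(\epsilon^2)$.

**The limiting potential.** For $|v|<1$,
$$\mathcal R[\delta_0(x-tv)]=\frac1{2\pi}\int_0^t\delta_0\big((t-\tau)^2-|x-\tau v|^2\big)\,d\tau=\frac{1_{|x|<t}}{4\pi t\,d(v,x/t)}.$$
Hence the current $J^\infty_\mu=\int v_\mu\,\delta_0(x-tv)\,d\mathfrak m(v)$ has retarded potential
$$U^\infty(t,x)=t^{-1}1_{|x|<t}\,\mathfrak a(x/t).$$

From now on take $\theta=10^{-3}=\kappa/4$ and $t\ge1$. Let $|\zeta|\le2\ell(t)$ and $\tau\le t$. By Lemma 2.1(d), (2.1) and (6.1), with $\Xi^0=0$,
$$\int e^{-i\zeta\cdot x}(J-J^\infty)^\mu(\tau,x)\,dx=\big\langle\dot\Xi^\mu(\tau)e^{-i\tau\zeta\cdot\mathbf v}f(\tau),f(\tau)\big\rangle+O(\epsilon^2\langle\tau\rangle^{-\kappa}).$$
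Multiply by $\sin((t-\tau)|\zeta|)$ and integrate over $[0,t]$. After integration by parts, the first term contributes $O(\epsilon^2(1+t|\zeta|+\log\langle t\rangle))$. Thus
$$|\zeta|\,|\hat U(t,\zeta)-\hat U^\infty(t,\zeta)|\lesssim\epsilon^2t^{1-\kappa}.$$
Integrating over $|\zeta|\le2\ell$ gives
$$\|\varphi(D/\ell)(U-U^\infty)(t)\|_\infty\lesssim\epsilon^2\ell^2t^{1-\kappa}\lesssim\epsilon^2t^{-1-2\theta}.$$

In the variable $w=x/t$, the operator $\varphi(D/\ell)$ is convolution with a Schwartz kernel of integral one and width comparable to $t^{-\theta}$. Let $|w|<1$. The mass of this kernel at distance more than $(1-|w|)/2$ is $O((t^\theta(1-|w|))^{-c})$. On the remaining region, use the Hölder continuity of $\mathfrak a$ for $U^\infty$, and (2.6) for $W$. Since $c\theta=25\delta$, we obtain
$$|tV(t,tw)-\mathfrak a(w)|\lesssim t^{-25\delta}(1-|w|)^{-c}.\tag{6.3}$$
By (5.3), $\|t(A-V)(t,t\,\cdot)\|_2\lesssim t^{-\theta/2+2\delta}$. Together with (6.3), this proves (1.5).

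**The phase.** By (6.3),
$$|\partial_t(\Theta(t,w)-\Lambda(w)\log t)|\lesssim t^{-1-25\delta}\gamma(w).$$
Put $F(t)=e^{-i\Lambda(\mathbf v)\log t}f(t)$. Using (5.5) and $\|f\|_{H^1}\lesssim\epsilon$, we get
$$\|F(t')-F(t)\|_2\lesssim\epsilon t^{-25\delta}\qquad(t\le t'\le2t).$$
Interpolate with $\|F\|_{H^{3/2}}\lesssim\epsilon t^\delta$ and sum over dyadic times. This shows that $F$ converges in $H^1$ to some $\psi_\infty$ at the rate $\epsilon t^{-\delta}$, which is (1.4). By (6.1), the velocity measure of $\psi_\infty$ is $\mathfrak m$. ∎

## 7. The data class and sharpness

**Proposition 7.1.**

(i) For $\sigma>\frac12$ close enough to $\frac12$, depending on $\nu_0$, the norms in Theorem 1 are bounded by a constant times (1.2).

(ii) For $\frac12<\sigma\le1$,
$$\|((-\Delta)^{-1}J[\psi_0],0)\|_{\mathcal M^\sigma}\lesssim\|\langle x\rangle^{\sigma/2}\psi_0\|_{H^{1+\sigma}}^2 .$$

By (ii), every spinor allowed in Theorem 1 has Maxwell data in $\mathcal M^\sigma$ that satisfy the Lorenz constraints (after decreasing $\sigma$ to at most $1$). One may take $a_0=\Delta^{-1}|\psi_0|^2$ and $\dot a_0=0$, with $(a_j)$ and $(\dot a_j)$ arbitrary divergence-free Schwartz fields.

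*Proof.* (i) The spinor bound is clear. Normalize (1.2) to one and take $q=0$. By Hardy's inequality, interpolation and duality, multiplication by $x_j/|x|$ is bounded on $\dot H^{\pm1/2}$. So the weights $|x|^j$ in (1.2) may be replaced by monomials of degree $j$. Plancherel's theorem then gives
$$\|\langle\lambda x\rangle^3g_\lambda\|_2\lesssim\lambda^{3/2},\qquad\|g_\lambda\|_2\lesssim\lambda^{3/2}\min(\lambda^{\nu_0},\lambda^{-9}).$$
Hence, for $0\le r\le3$,
$$\|\langle\lambda x\rangle^rg_\lambda\|_2\lesssim\lambda^{3/2}\min(\lambda^{\nu_0},\lambda^{-9})^{1-r/3}.$$
Note that $w_\lambda\lesssim(1+\lambda)\langle\lambda x\rangle$, and let $\sigma<\frac34$. The choice $r=1$ controls the $L^2$ term of the $\mathcal M^\sigma$ norm. The choice $r=\frac94$ and Cauchy–Schwarz give
$$\|w_\lambda^\sigma g_\lambda\|_1\lesssim(1+\lambda)^\sigma\min(\lambda^{\nu_0/4},\lambda^{-9/4}).$$
This controls the $L^1$ term when $\sigma-\frac12\le\nu_0/4$.

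(ii) Put $q=\frac1{4\pi}\int J$ and $\varrho=J+q\Delta\Phi$. Then $\int\varrho=0$ and $b=(-\Delta)^{-1}\varrho$. A product of two $H^{1+\sigma}$ functions lies in $B^{1+\sigma}_{1,\infty}\cap H^{1+\sigma}$. So $\langle x\rangle^\sigma\varrho$ is bounded in this space by the right side of (ii). This controls all $\lambda\ge1$, where $w_\lambda\sim\lambda\langle x\rangle$.

For $\lambda\le1$, let $k_\lambda=\lambda^3k(\lambda\,\cdot)$ be the Schwartz kernel of $\dot P_\lambda\nabla^2\Delta^{-1}$. For $p=1,2$,
$$\|w_\lambda^\sigma\,(k_\lambda(\cdot-y)-k_\lambda)\|_p\lesssim(\lambda|y|)^\sigma.$$
Since $\varrho$ has mean zero, $\|w_\lambda^\sigma g_\lambda\|_p\lesssim\lambda^\sigma\||y|^\sigma\varrho\|_1$, which suffices. ∎

**Proof of Theorem 2.** We use the following part of [CS, Theorem 1.1]. For small $h>0$ and $\omega=-\sqrt{1-h^2}$, system (1.1) has a Lorenz gauge solution
$$\psi=e^{-i\omega t}\phi_h(x),\qquad A=(-\Delta)^{-1}J[\phi_h],\qquad\phi_h(x)=h^2\Psi_h(hx),$$
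where $\Psi_h$ converges in $H^2$ to a nonzero limit as $h\to0$.

We claim that $\Psi_h$ is bounded in the Schwartz class along any sequence $h\to0$. Put $B_h=(-\Delta)^{-1}J[\Psi_h]$. By the $H^2$ convergence, the $B_h$ are uniformly bounded and tend to zero at infinity, uniformly along the sequence. Since $H^2-\omega^2=-\Delta+h^2$, rescaling the equation $(H-\omega)\phi_h=\mathbf A\phi_h$ gives
$$\Psi_h=(h\alpha^jD_j+\beta+\omega)(1-\Delta)^{-1}(\mathbf B_h\Psi_h).\tag{7.1}$$
The kernel of this operator is $O((|y|^{-1}+|y|^{-2})e^{-|y|})$. With $e_R=e^{\min(|y|,R)/2}$, Young's inequality gives
$$\|e_R\Psi_h\|_2\le C\|e_R\mathbf B_h\Psi_h\|_2,$$
with $C$ independent of $h$ and $R$. Outside a fixed ball we have $C|\mathbf B_h|\le\frac12$, so that region can be absorbed. Letting $R\to\infty$ yields $\|e^{|y|/2}\Psi_h\|_2\lesssim1$.

Moreover, for $k\ge2$, a uniform $H^k$ bound on $\Psi_h$ gives a uniform bound on $\|\nabla^{\le k}B_h\|_\infty$. By (7.1) it then gives a uniform $H^{k+1}$ bound. Interpolation proves the claim.

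It follows that $\|\langle x\rangle^r\phi_h\|_{H^N}\lesssim_{r,N}h^{1/2-r}$ for all $r\ge0$ and all $N$. By Proposition 7.1(ii),
$$\|\langle x\rangle^{\sigma_0}\phi_h\|_{H^N}+\|(A,0)\|_{\mathcal M^\sigma}\lesssim h^{\frac12-\sigma_0}+h^{1-\sigma}\longrightarrow0 .$$

The function $|\psi|$ is nonzero and independent of time, so (1.3) fails. Suppose (1.4) held for some real $\Lambda$ and some $\psi_\infty$. Then $f(t)=e^{it(H-\omega)}\phi_h$ would satisfy $\|f(t+\tau)-f(t)\|_2\to0$ for every fixed $\tau$. This norm does not depend on $t$, so $H\phi_h=\omega\phi_h$. That is impossible, since $|\omega|<1$. ∎
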